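\documentclass[10pt,twoside]{amsart}
\usepackage{latexsym,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\cont}{\mathrm{cont}}
\newcommand{\one}{\mathbf{1}}

\title[Homology of general linear groups over local fields]{The mod 2 homology of general linear groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a non-archimedean local field $F$ of odd residue characteristic, we determine the optimal stability range for the mod $2$ homology of the abstract groups $\GL_n(F)$. Its slope is twice that of Suslin's theorem.
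It follows that the abstract and the continuous mod $2$ cohomology of $\GL_n(F)$ agree in degrees $\leq 2n-2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The purpose of this paper is to find the exact range in which the mod $2$ homology of general linear groups over local fields is stable, and to compare abstract with continuous cohomology in that range.

Let $F$ be a non-archimedean local field, that is, a finite extension of $\mathbb{Q}_p$ or of $\mathbb{F}_p((t))$.
We embed $\GL_{n-1}(F)$ in $\GL_n(F)$ by block sum with the identity.
Homology and cohomology refer to the underlying abstract groups unless the contrary is indicated.
Our main result combines Theorem \ref{thm:stability} and Proposition \ref{prop:sharp} below.

\begin{theorem}
\label{intro:stability}
Let $F$ be a non-archimedean local field of odd residue characteristic. Then
$$H_d(\GL_n(F),\GL_{n-1}(F);\Z/2)=0\qquad\text{for } d<2n-2.$$
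For every $n\geq 2$, this group is non-zero when $d=2n-2$.
\end{theorem}

Thus, for $d\leq 2n-2$ we have isomorphisms
$$H_d(\GL_n(F);\Z/2)\stackrel{\cong}{\longrightarrow}H_d(\GL_{n+1}(F);\Z/2)\stackrel{\cong}{\longrightarrow}H_d(\GL_{n+2}(F);\Z/2)\stackrel{\cong}{\longrightarrow}\cdots$$
Suslin \cite{SuslinGL} proved such isomorphisms for $d\leq n$ and all infinite fields, and he identified the first integral obstruction with the Milnor $K$-group $K_n^M(F)$.
For a local field and $n\geq 3$ this obstruction vanishes modulo $2$, which leaves open how far stability extends.
Galatius, Kupers and Randal-Williams \cite{GKRW} obtained a slope strictly between $1$ and $2$ for algebraically closed fields and finite coefficients. Their argument uses the divisibility of $F^*$, which fails here.
As far as we know, the best slope in print for local fields is Suslin's.
\vspace{1ex}

The conjectures of Milnor \cite{Milnor} and Friedlander \cite{FM} predict that, with finite coefficients, the cohomology of a Lie group or an algebraic group does not change when the group is made discrete.
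The corresponding problem for $p$-adic groups is whether continuous and abstract cohomology agree; see \cite{FKRS} for the case of pro-$p$ groups.
For $\GL_n(F)$, Suslin's stability and rigidity theorems \cite{SuslinGL}, \cite{SuslinLocal} give access to degrees up to $n$.
In Theorem \ref{thm:comparison} we essentially double this range.

\begin{theorem}
\label{intro:comparison}
Let $F$ be a non-archimedean local field of odd residue characteristic. Then the comparison map
$$H^d_{\cont}(\GL_n(F);\Z/2)\longrightarrow H^d(\GL_n(F);\Z/2)$$
is bijective for $d\leq 2n-2$ and injective for $d=2n-1$.
In particular, the group $H_d(\GL_n(F);\Z/2)$ is finite for $d\leq 2n-2$.
\end{theorem}

Theorem \ref{intro:stability} settles the stability problem for these fields and coefficients.
Theorem \ref{intro:comparison} is a partial result on the comparison problem: we prove nothing in higher degrees.
Neither theorem treats odd primes as coefficients, or dyadic fields.
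\vspace{2ex}

The proof starts from the theorem of \cite{GKRW} that the twofold bar construction on the chains of the groups $\GL_n(F)$ is computed by homology with coefficients in the tensor square of the Steinberg module.
The new input is Theorem \ref{thm:countable}, which says that modulo $2$ the first homology group with these coefficients is countable.
We describe that group by symbols attached to points in general position.
The symbols and the relation between them are mod $2$ versions of the Steinberg polylogarithms of Charlton--Radchenko--Rudenko \cite{CRR} and of the decomposition relation of Kupers--Rudenko--Sierra \cite{KRS}, which are stated there with rational coefficients.
By applying this relation at degenerate points we obtain a duplication formula in every rank.
In rank $2$ it is the duplication formula for the dilogarithm used by Dupont and Sah \cite{DupontSah}.
Since squares are open in $F^*$, the formula makes the symbols locally constant.

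Countability then allows us to replace arbitrary cochains by Borel cochains.
A similar link between countability and Friedlander's conjecture is due to Jardine; see \cite[Chapter 5]{Knudson}.
Finally, the Borel theory is computed on the Bruhat--Tits building, where the range $2n-2$ appears.
\vspace{1ex}

Throughout, $k=\Z/2$. Chains, cochains and homology have coefficients in $k$ unless others are shown, and tensor products are over $k$. We write $G_n=\GL_n(F)$. Finite sets count as countable.

\section{The double Steinberg module}
\label{sec:words}

In this section $F$ is any field.
Let $V$ be an $F$-vector space of dimension $n$.
A {\em word} in $V$ is a sequence $[L_1|\cdots|L_n]$ of lines, its {\em letters}, such that $V=L_1\oplus\cdots\oplus L_n$.
We often denote a line by a vector spanning it.

For a plane $\Pi$, let $\St(\Pi)$ be the kernel of the augmentation on the $k$-vector space with basis the lines in $\Pi$.
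For distinct lines $L,L'\subset \Pi$ put $L\cdot L'=(L)+(L')\in\St(\Pi)$.
For three distinct lines in a plane we have
\begin{equation}
\label{eqn:arnold}
L\cdot L'=L'\cdot L,\qquad L\cdot L'+L'\cdot L''+L''\cdot L=0.
\end{equation}
A $k$-linear combination of words is {\em integrable} if, for each $1\leq i<n$, it is killed by the map
$$[L_1|\cdots|L_n]\mapsto [L_1|\cdots|L_i\cdot L_{i+1}|\cdots|L_n].$$
The target of this map is the direct sum of the spaces $\St(\Pi)$ over all decompositions $V=L_1\oplus\cdots\oplus L_{i-1}\oplus\Pi\oplus L_{i+2}\oplus\cdots\oplus L_n$.

Let $S(V)$ be the $\GL(V)$-module of integrable combinations. In particular, $S(0)=k$. We write $S_n=S(F^n)$.
The module $S(V)$ is the top homology of the bar complex of the algebra of Steinberg modules.
Miller, Patzt and Wilson \cite{MPW} show that this bar complex has, over $\Z$, no other homology, and that its top homology is the tensor square of the Steinberg module.
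Hence there is an equivariant isomorphism
\begin{equation}
\label{eqn:MPW}
S(V)\cong \St(V)\otimes\St(V),
\end{equation}
where $\St(V)$ is the Steinberg module over $k$.
As in any bar construction of a commutative algebra, shuffling words defines a product
$S(V_1)\otimes S(V_2)\to S(V_1\oplus V_2)$.

\begin{construction}
For linearly independent vectors $v_1,\dots,v_r$ we define a combination $I[v_1,\dots,v_r]$ of words in their span.
For $r=0$ it is the empty word. For $r\geq 1$ put $v_{r+1}=0$ and
\begin{align*}
I[v_1,\dots,v_r]={}&\sum_{i=1}^{r}\big[\,I[v_1,\dots,\widehat{v_i},\dots,v_r]\,\big|\,v_i-v_{i+1}\big]\\
&+\sum_{i=2}^{r}\big[\,I[v_1,\dots,\widehat{v_i},\dots,v_r]\,\big|\,v_i-v_{i-1}\big].
\end{align*}
This is the usual recursion for the differential of an iterated integral.
All letters are of the form $v_i$ or $v_i-v_j$.
\end{construction}

\begin{lemma}
\label{lem:I}
The combination $I[v_1,\dots,v_r]$ is integrable.
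If $h$ is a linear form with $h(v_i)=1$ for all $i$, then $[v_1|\cdots|v_r]$ occurs in it, and no other word occurring in it has all its letters outside $\ker h$.
\end{lemma}

\begin{proof}
In the recursion, the only last letter outside $\ker h$ is $v_r-v_{r+1}=v_r$. The second assertion follows by induction.

By induction, integrability need only be checked in the last two positions.
Apply the recursion twice, and collect the terms in which the omitted vectors are $v_i$ and $v_j$, where $i<j$.
If $j>i+1$, the two orders of omission cancel by the first relation in (\ref{eqn:arnold}).
If $j=i+1$, put $a=i-1$ and $b=j+1$, and write $\ell_{xy}$ for the line spanned by $v_x-v_y$.
The contribution of the last two positions is
$$(\ell_{aj}+\ell_{jb})\cdot(\ell_{ai}+\ell_{ij})+(\ell_{ai}+\ell_{ib})\cdot(\ell_{ij}+\ell_{jb}),$$
where the terms involving $a$ are absent if $i=1$.
The terms $\ell_{jb}\cdot\ell_{ai}$ and $\ell_{ai}\cdot\ell_{jb}$ cancel.
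The remaining terms form the second relation in (\ref{eqn:arnold}) for the triangles $\{a,i,j\}$ and $\{i,j,b\}$.
\end{proof}

\begin{proposition}
\label{prop:decomposition}
Let $h$ be a non-zero linear form on $V$. Then the maps $u\mapsto u\cdot I[v_1,\dots,v_r]$ define an isomorphism
$$\bigoplus_{(W;v_1,\dots,v_r)}S(W)\stackrel{\cong}{\longrightarrow}S(V).$$
Here $W$ runs over the subspaces of $\ker h$, and $(v_1,\dots,v_r)$ over the ordered bases of complements of $W$ in $V$ with $h(v_i)=1$ for all $i$.
The component of $w\in S(V)$ in the summands with $W=0$ is
\begin{equation}
\label{eqn:component}
\sum I[\,v_1/h(v_1),\dots,v_n/h(v_n)\,],
\end{equation}
the sum being over the words $[v_1|\cdots|v_n]$ of $w$ with all $h(v_i)\neq 0$.
\end{proposition}

\begin{proof}
Call a letter {\em horizontal} if it lies in $\ker h$.
The {\em initial part} of a non-zero combination of words is the sum of those of its words that have the least number of horizontal letters.
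By Lemma \ref{lem:I}, if $0\neq u\in S(W)$, then the initial part of $u\cdot I[v_1,\dots,v_r]$ is the shuffle of $u$ with $[v_1|\cdots|v_r]$.
Its words have $\dim W$ horizontal letters.
For distinct indices $(W;v_1,\dots,v_r)$ these shuffles have no word in common.
This proves injectivity and, once surjectivity is known, formula (\ref{eqn:component}).

Let $0\neq w\in S(V)$, and let $m$ be the number of horizontal letters in the words of its initial part.
Consider a word with $m$ horizontal letters in which a horizontal letter $L'$ is adjacent to a non-horizontal letter $L$.
The only horizontal line in $L\oplus L'$ is $L'$, and $w$ contains no word with $m-1$ horizontal letters.
Take the coefficient of $(L)$ in the integrability condition at that position.
We find that the given word, and the word with $L$ and $L'$ exchanged, have the same coefficient in $w$.
Therefore the initial part of $w$ is a sum of shuffles of horizontal words with non-horizontal words.

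Now fix a non-horizontal word $[v_1|\cdots|v_{n-m}]$, normalised by $h(v_i)=1$, and a complement $W\subset\ker h$ of its span.
Let $u$ be the sum of the words $x$ in $W$ such that $[x|v_1|\cdots|v_{n-m}]$ occurs in $w$.
Integrability of $w$ in the first $m$ positions says that $u\in S(W)$.
Subtract all the corresponding elements $u\cdot I[v_1,\dots,v_{n-m}]$ from $w$.
Every word of the result has more than $m$ horizontal letters.
Surjectivity follows by descending induction on $m$.
\end{proof}

\begin{corollary}
\label{cor:mirabolic}
For $\dim V=n\geq 1$ and all $j$, we have
$$H_j\big(\GL(V);S(V)\otimes k[V^*\setminus 0]\big)\cong\bigoplus_{m=0}^{n-1}H_j(G_m;S_m).$$
\end{corollary}

\begin{proof}
By Shapiro's lemma, the left side is $H_j(P;S(V))$, where $P$ is the stabiliser of a non-zero form $h$.
The isomorphism of Proposition \ref{prop:decomposition} is $P$-equivariant.
The group $P$ is transitive on the indices with $\dim W=m$, with stabiliser $\GL(W)$.
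Now apply Shapiro's lemma again.
\end{proof}

\section{A duplication formula}
\label{sec:duplication}

In this section $F$ is a local field of characteristic not $2$.
Thus $F$ has a countable dense subset, and the squares form an open subgroup of finite index in $F^*$.
Our aim is the following result.

\begin{theorem}
\label{thm:countable}
For all $n\geq 0$, the groups $H_0(G_n;S_n)$ and $H_1(G_n;S_n)$ are countable.
\end{theorem}

The case $n=0$ is trivial.
For the rest of the section we fix $n\geq 1$ and assume the theorem in all smaller ranks.
Put $V=F^n$, and let $N$ be the kernel of the augmentation $k[V^*\setminus 0]\to k$.
By Corollary \ref{cor:mirabolic}, the groups $H_j(G_n;S_n\otimes k[V^*\setminus 0])$ are countable for $j=0,1$.
By the long exact homology sequence, it suffices to show that
$$A=H_0(G_n;S_n\otimes N)$$
is countable.
This group is generated by the classes $c(h,h';w)$ of $w\otimes((h)+(h'))$, where $w\in S_n$ and $h,h'\in V^*\setminus 0$.
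They are linear in $w$ and satisfy
\begin{equation}
\label{eqn:cocycle}
c(h,h';w)+c(h',h'';w)=c(h,h'';w).
\end{equation}

\begin{lemma}
\label{lem:products}
Let $A_0\subset A$ be generated by the classes $c(h,h';w_1\cdot w_2)$, where $V=V_1\oplus V_2$ with $V_1,V_2\neq 0$ and $w_i\in S(V_i)$. Then $A_0$ is countable.
\end{lemma}

\begin{proof}
There are finitely many orbits of decompositions, so we may fix one.
Put $L=\GL(V_1)\times\GL(V_2)$ and $T=S(V_1)\otimes S(V_2)$.
The classes in question come from the middle term of the exact sequence
$$H_1(L;T)\longrightarrow H_0(L;T\otimes N)\longrightarrow H_0(L;T\otimes k[V^*\setminus 0]).$$
The left term is countable by the K\"unneth formula and the induction hypothesis.
The right term is a direct summand of the tensor product of the groups $H_0(\GL(V_i);S(V_i)\otimes k[V_i^*])$, $i=1,2$.
These are countable by the induction hypothesis and Corollary \ref{cor:mirabolic}.
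\end{proof}

Let $e_1,\dots,e_n$ be the standard basis of $V$, and put $e_0=0$.
We identify a linear form with the vector $x=(x_1,\dots,x_n)$ of its values on this basis, and we always put $x_0=0$.
Write $\one=(1,\dots,1)$ and $w_0=I[e_1,\dots,e_n]$.
For $x\neq 0$ define the {\em symbol}
$$\langle x\rangle=c(\one,x;w_0)\in A/A_0.$$
The group $G_n$ is transitive on ordered bases.
Hence Proposition \ref{prop:decomposition} gives, for all $h,h'$ and $w$, the equality
\begin{equation}
\label{eqn:general}
c(h,h';w)=\sum\Big\langle \frac{h'(v_1)}{h(v_1)},\dots,\frac{h'(v_n)}{h(v_n)}\Big\rangle\quad\text{in } A/A_0,
\end{equation}
where the sum is over the words $[v_1|\cdots|v_n]$ of $w$ with all $h(v_i)\neq 0$.

The letters of $w_0$ are the lines spanned by $e_i-e_j$, where $0\leq i<j\leq n$.
We regard them as edges $ij$ of the complete graph on $\{0,\dots,n\}$.
Then each word of $w_0$ is a spanning tree with ordered edges.
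Let $\mathcal{T}$ be the set of these words.
For $w=w_0$, equations (\ref{eqn:cocycle}) and (\ref{eqn:general}) give
\begin{equation}
\label{eqn:trees}
\langle x\rangle+\langle y\rangle=\sum_{T}\Big\langle\Big(\frac{x_i-x_j}{y_i-y_j}\Big)_{ij\in T}\Big\rangle\qquad (x,y\neq 0),
\end{equation}
where $T$ runs over the trees in $\mathcal{T}$ with $y_i\neq y_j$ on every edge.

Taking $x=\lambda\mu\one$ and $y=\lambda\one$, and using Lemma \ref{lem:I}, we see that $\lambda\mapsto\langle\lambda\one\rangle$ is a homomorphism $F^*\to A/A_0$.
It kills squares, so its image is finite.
Let $B$ be the quotient of $A/A_0$ by this image. From now on we compute in $B$.
By (\ref{eqn:trees}) we have
\begin{equation}
\label{eqn:scale}
\langle\lambda x\rangle=\langle x\rangle\qquad(\lambda\in F^*).
\end{equation}
We call $x$ {\em generic} if $x_0,x_1,\dots,x_n$ are distinct.

\begin{proposition}[Duplication]
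\label{prop:duplication}
There is an element $\gamma\in B$ such that $\langle x_1^2,\dots,x_n^2\rangle=\gamma$ for all generic $x$.
\end{proposition}

\begin{proof}
Write $x^2=(x_1^2,\dots,x_n^2)$.
Applying (\ref{eqn:trees}) to $x^2$ and $x$ gives
\begin{equation}
\label{eqn:square}
\langle x^2\rangle+\langle x\rangle=\sum_{T\in\mathcal{T}}\big\langle (x_i+x_j)_{ij\in T}\big\rangle.
\end{equation}
We evaluate the right side in a second way.
For $\zeta\in\{\pm1\}^n$ put $\zeta_0=1$ and $\zeta x=(\zeta_1x_1,\dots,\zeta_nx_n)$.
If $\zeta\neq\one$, apply (\ref{eqn:trees}) to $\zeta x$ and $y=\zeta-\one$.
A tree contributes exactly when $\zeta_i\neq\zeta_j$ on each of its edges, and on such an edge
$$\frac{\zeta_ix_i-\zeta_jx_j}{\zeta_i-\zeta_j}=\frac{x_i+x_j}{2}.$$
A spanning tree has exactly one such colouring of its vertices with $\zeta_0=1$, and this colouring is not constant.
Summing over $\zeta$ and using (\ref{eqn:scale}), we obtain
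$$\sum_{\zeta\neq\one}\big(\langle\zeta x\rangle+\langle\zeta-\one\rangle\big)=\sum_{T\in\mathcal{T}}\big\langle (x_i+x_j)_{ij\in T}\big\rangle.$$
Put $\gamma=\sum_{\zeta\neq\one}\langle\zeta-\one\rangle$. Comparison with (\ref{eqn:square}) yields
$$\langle x^2\rangle=\gamma+\sum_{\zeta\in\{\pm1\}^n}\langle\zeta x\rangle.$$
By (\ref{eqn:scale}), the terms for $\zeta$ and $-\zeta$ in the last sum are equal, so they cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:countable}]
By Lemma \ref{lem:products} and the preceding discussion, it remains to show that $B$ is countable.

First, $B$ is generated by the symbols of generic vectors.
Indeed, we have $c(h,h';w)=c(h,h'';w)+c(h',h'';w)$ for any $h''\neq 0$.
Expand both terms on the right by (\ref{eqn:general}).
The letters of a word are linearly independent, so all the resulting symbols are generic once $h''$ avoids finitely many hyperplanes.

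Let $D\subset F^n$ be a countable dense subset, and let $x$ be generic.
Choose a generic $y\in D$ so close to $x$ that all the ratios $(x_i-x_j)/(y_i-y_j)$ are squares.
By avoiding finitely many hyperplanes, we can also arrange that the $n$ ratios belonging to any one tree are distinct.
Then every term on the right of (\ref{eqn:trees}) is the symbol of the square of a generic vector.
By Proposition \ref{prop:duplication}, we have $\langle x\rangle\in\langle y\rangle+k\gamma$.
Thus $B$ is generated by $\gamma$ and the symbols $\langle y\rangle$ with $0\neq y\in D$.
\end{proof}

\section{Continuous cohomology}
\label{sec:continuous}

From now on $F$ is non-archimedean, with ring of integers $\OO$, uniformiser $\pi$, and residue field $\kappa$ of odd characteristic $p$.
We write $H^c_*$ for the homology of the $k$-linear dual of the continuous cochain complex.
Relative groups are defined by mapping cones.

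Let $X_n$ be the simplicial set whose $j$-simplices are the chains of $\OO$-lattices
\begin{equation}
\label{eqn:chain}
L_0\subset L_1\subset\cdots\subset L_j\subset\pi^{-1}L_0
\end{equation}
in $F^n$, equalities being allowed.
This is the extended Bruhat--Tits building of $G_n$. Its realisation is the space of norms of \cite{GI}, and it is contractible.
To the chain (\ref{eqn:chain}) we attach the $\kappa$-vector spaces
$$V_0=\pi^{-1}L_0/L_j,\qquad V_i=L_i/L_{i-1}\quad(1\leq i\leq j).$$
Their dimensions add up to $n$ and determine the orbit of the chain.
The stabiliser of the chain is a parahoric subgroup. It is an extension of $\prod_i\GL(V_i)$ by a pro-$p$ group.
Since $p$ is odd, its continuous cohomology is the cohomology of $\prod_i\GL(V_i)$.

The spectral sequence for the action on $X_n$ therefore shows that $H^*_{\cont}(G_n)$ is finite dimensional in each degree.
Using products of buildings, we see in the same way that the K\"unneth formula holds for the continuous cohomology of finite products of groups $G_n$ and parahoric subgroups.

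\begin{proposition}
\label{prop:continuous}
We have $H^c_d(G_n,G_{n-1})=0$ for $d<2n-2$.
\end{proposition}

\begin{proof}
Let $E=\bigoplus_{m\geq0}H_*(\GL_m(\kappa))$, with the product given by block sum. We call $m$ the rank.
By Quillen's computation \cite[Theorem 3]{QuillenFinite},
$$E=k[\xi_0,\xi_1,\dots]\otimes\Lambda[\eta_1,\eta_2,\dots],$$
where all generators have rank $1$, $\deg\xi_i=2i$ and $\deg\eta_i=2i-1$.

The $j$-th column of the spectral sequence converging to $H^c_*(G_n)$ is the rank $n$ part of $E^{\otimes(j+1)}$.
A face map replaces two cyclically adjacent spaces $V_i$ by an extension of one by the other.
A parabolic subgroup of $\GL_m(\kappa)$ has the same mod $2$ homology as its Levi factor.
Hence the face map induces multiplication of the two corresponding factors, and the first page is the Hochschild complex of $E$.

The equivariant map $X_{n-1}\to X_n$ given by $L\mapsto L\oplus\OO$ adds a line to $V_0$.
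On the first page it is multiplication by $\xi_0$ in the zeroth factor, which is injective.
We obtain a spectral sequence converging to $H^c_*(G_n,G_{n-1})$ whose second page is the rank $n$ part of
$$HH_*(E;E/\xi_0)\cong (E/\xi_0)\otimes\Lambda[d\xi_0,d\xi_1,\dots]\otimes\Gamma[d\eta_1,d\eta_2,\dots].$$
Here $\Gamma$ denotes divided powers. The classes $d\xi_i$ and $d\eta_i$ have rank $1$ and total degrees $2i+1$ and $2i$, respectively.
The only generators of degree less than twice their rank are $\eta_1$ and $d\xi_0$.
Both have rank $1$ and degree $1$, and both are exterior.
So every non-zero class of rank $n$ has total degree at least $2n-2$.
\end{proof}

\section{Borel cochains}
\label{sec:borel}

Let $Y$ be a simplicial object in second countable locally compact Hausdorff spaces.
We write $H_*(Y)$ and $H^*(Y)$ for the homology and cohomology of the underlying simplicial set.
The Borel functions $Y_d\to k$ form a subcomplex $M^*(Y)$ of its cochain complex.

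\begin{lemma}
\label{lem:borel}
Assume that $H_d(Y)$ is countable for $d\leq r$.
Then the map $H^d(M^*(Y))\to H^d(Y)$ is bijective for $d\leq r$ and injective for $d=r+1$.
\end{lemma}

\begin{proof}
The chain group $C_d=k[Y_d]$ is the set of finite subsets of $Y_d$.
It is a standard Borel space on which addition and $\partial$ are Borel, and the linear extension of a Borel map on $Y_d$ is Borel.
For $d\leq r$ choose a linear map $i:H_d(Y)\to C_d$ selecting representative cycles.
We construct Borel linear maps $\rho:C_d\to H_d(Y)$ and $s:C_d\to C_{d+1}$ such that
\begin{equation}
\label{eqn:homotopy}
1=i\rho+\partial s+s\partial\qquad\text{on }C_d,\quad d\leq r.
\end{equation}
Note that (\ref{eqn:homotopy}) forces $\rho$ to vanish on boundaries.

Consider the Borel map
$$H_d(Y)\times\coprod_{m\geq0}Y_{d+1}^m\longrightarrow C_d,\qquad(\alpha,y_1,\dots,y_m)\mapsto i\alpha+\partial(y_1+\cdots+y_m).$$
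Its image is the group of cycles.
For fixed $\alpha$ and $m$, its fibre over $z$ is closed in $Y_{d+1}^m$.
Indeed, the fibre is defined by the condition that the faces of the $y_j$, together with the simplices of $z+i\alpha$, can be grouped into pairs of equal elements.
So the fibres are $\sigma$-compact.
The theorem of Arsenin and Kunugui \cite[Theorem 18.18]{Kechris} says that a Borel relation with $\sigma$-compact sections has a Borel uniformisation.
Hence our map has a Borel section over the cycles.

Suppose that $\rho$ and $s$ have been defined below degree $d$.
For $x\in Y_d$, the chain $x+s\partial x$ is a cycle.
Applying the section to it defines $\rho x$ and $sx$, and we extend linearly. This gives (\ref{eqn:homotopy}).

A cocycle $\varphi$ of degree at most $r$ equals $\varphi i\rho+\delta(\varphi s)$, and $\varphi i\rho$ is a Borel cocycle. This proves surjectivity.
If $\varphi=\delta\psi$ is Borel of degree at most $r+1$, then $\psi'=\psi i\rho+\varphi s$ is Borel, and $\psi=\psi'+\delta(\psi s)$.
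Hence $\varphi=\delta\psi'$, which proves injectivity.
\end{proof}

We next attach algebras to the abstract and to the Borel theory.
For a groupoid $\mathcal{G}$ in standard Borel spaces, let $M^*(\mathcal{G})$ be the complex of Borel cochains on its nerve.
Borel natural isomorphisms induce simplicial homotopies.
So $M^*$ is a functor from the $2$-category of such groupoids to the derived $\infty$-category of $k$. It is lax symmetric monoidal for the external product.
For a totally disconnected, second countable, locally compact group, Borel and continuous cohomology with coefficients in $k$ agree \cite[Theorem 1]{Wigner}.

Consider the groupoids that are Borel equivalent to a finite disjoint union of finite products of groups $G_n$ and parahoric subgroups.
By Section \ref{sec:continuous}, on these groupoids $M^*$ has finite dimensional cohomology in each degree and satisfies the K\"unneth formula.
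On them, the linear dual $M_*$ is therefore a symmetric monoidal functor, and evaluation of cochains is a symmetric monoidal transformation $C_*\to M_*$ from ordinary chains.
We apply this to the groupoid of $F$-vector spaces under direct sum, graded by dimension.
The result is a map of graded $E_\infty$-algebras over $k$,
$$R\longrightarrow R^c,\qquad H_d(R(n))=H_d(G_n),\quad H_d(R^c(n))=H^c_d(G_n).$$

All graded algebras $A$ below have $A(0)=k$.
They are augmented by projection to rank $0$, and $\overline{A}$ denotes the augmentation ideal.
Tensor products are derived.
The bar construction $\Sigma A=k\otimes_Ak$ is the suspension of $A$ in augmented $E_\infty$-algebras.
We use the following result of \cite[\S\S5--6]{GKRW}, where it is stated for $E_2$-homology, with degrees shifted by $2$.
For an infinite field $F$ and $n\geq 1$,
\begin{equation}
\label{eqn:GKRW}
H_d\big((\Sigma^2R)(n)\big)\cong H_{d-2n}\big(G_n;\St(F^n)\otimes\St(F^n)\big).
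\end{equation}
In particular, this group vanishes for $d<2n$.

\begin{proposition}
\label{prop:doublebar}
The map $H_d((\Sigma^2R)(n))\to H_d((\Sigma^2R^c)(n))$ is bijective for $d\leq 2n+1$ and surjective for $d=2n+2$.
\end{proposition}

\begin{proof}
We may assume $n\geq 1$.
For a finite pointed set $T$, let $D(T)$ be the space of decompositions $F^n=\bigoplus_{t\in T\setminus *}V_t$, together with an isolated base point.
A pointed map $f:T\to T'$ acts by adding up the summands in each fibre, unless $f(t)=*$ for some $t$ with $V_t\neq0$. In that case the decomposition is sent to the base point.
The space $D(T)$ is locally compact, and these maps are continuous and $G_n$-equivariant.

Apart from the base point, $D(T)$ is a finite disjoint union of orbits $G_n/L$, with $L$ a product of general linear groups.
Each map $G_n\to G_n/L$ has a Borel section.
Hence the reduced chains of the action groupoid of $G_n$ on $D(T)$ compute the rank $n$ part of $R^{\otimes(T\setminus*)}$, and the functor $M_*$ does the same for $R^c$.
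The maps $f$ induce the maps given by multiplication and augmentation.

Now let $T$ run through a finite simplicial model $S^2_\bullet$ of the $2$-sphere, and let $Y$ be the diagonal of the pointed Borel construction $D(S^2_\bullet)\wedge_{G_n}(EG_n)_+$.
The reduced homology of $Y$ is that of $(\Sigma^2R)(n)$.
The reduced cohomology of $M^*(Y)$ is finite dimensional in each degree and dual to the homology of $(\Sigma^2R^c)(n)$.
By (\ref{eqn:MPW}), (\ref{eqn:GKRW}) and Theorem \ref{thm:countable}, the groups $H_d(Y)$ are countable for $d\leq 2n+1$.
The proposition is the dual of Lemma \ref{lem:borel} with $r=2n+1$.
\end{proof}

\section{Stability}
\label{sec:stability}

For a graded complex $N$ and an integer $c$, we write $N\geq c$ if
$$H_d(N(n))=0\qquad\text{for all }n\text{ and all }d<2n+c.$$
This condition is preserved by extensions and colimits.
If $N\geq c$ and $N'\geq c'$, then $N\otimes N'\geq c+c'$ and $N[1]\geq c+1$.

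\begin{lemma}
\label{lem:connectivity}
Let $A$ be a graded $E_\infty$-algebra with $A(0)=k$, and let $N$ be a graded $A$-module.
\begin{enumerate}
\item If $A\geq0$ and $N\geq c$, then $k\otimes_AN\geq c$.
\item If $c\geq 0$ and $\overline{\Sigma A}\geq c+1$, then $\overline{A}\geq c$.
\item The module $N$ has a filtration, finite in each rank, whose quotients are the free modules $A\otimes(k\otimes_AN)(m)$, $m\geq0$, with generators in rank $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bar filtration of $k\otimes_AN$ has quotients $\overline{A}^{\otimes j}[j]\otimes N$, $j\geq 0$. This proves (1).

For (2), we use induction on the rank $n$.
In rank $n$, the cofibre of $\overline{A}[1]\to\overline{\Sigma A}$ is filtered with quotients $\overline{A}^{\otimes j}[j]$, $j\geq2$.
These involve only smaller ranks of $A$, so their homology vanishes in degrees below $2n+j(c+1)$.
Since $j(c+1)\geq c+2$, the long exact sequence gives the claim in rank $n$.

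For (3), let $m$ be the lowest rank in which $N$ is non-zero. Then $N(m)\simeq(k\otimes_AN)(m)$.
The cofibre of $A\otimes N(m)\to N$ vanishes in ranks $\leq m$, and we repeat the construction.
\end{proof}

Let $C$ be the cofibre of $R\to R^c$, considered as an $R$-module. Note that $C(0)=0$.

\begin{proposition}
\label{prop:cells}
We have $k\otimes_RC\geq1$.
\end{proposition}

\begin{proof}
Consider the $E_\infty$-algebra $Q=k\otimes_RR^c$. Its augmentation ideal is $k\otimes_RC$.
Suspension preserves pushouts, so $\Sigma^2Q\simeq k\otimes_{\Sigma^2R}\Sigma^2R^c$.
If $\Delta$ denotes the cofibre of $\Sigma^2R\to\Sigma^2R^c$, it follows that
$$\overline{\Sigma^2Q}\simeq k\otimes_{\Sigma^2R}\Delta.$$
We have $\Sigma^2R\geq0$ by (\ref{eqn:GKRW}), and $\Delta\geq3$ by Proposition \ref{prop:doublebar}.
Lemma \ref{lem:connectivity}\,(1) gives $\overline{\Sigma^2Q}\geq3$.
Two applications of Lemma \ref{lem:connectivity}\,(2) give first $\overline{\Sigma Q}\geq2$ and then $\overline{Q}\geq1$.
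\end{proof}

Let $\sigma\in H_0(R(1))$ be the class of a point. Multiplication by $\sigma$ is the stabilisation map.
For an $R$-module $N$, let $N/\sigma$ be the cofibre of multiplication by $\sigma$. Thus
$$H_d((R/\sigma)(n))=H_d(G_n,G_{n-1}),\qquad H_d((R^c/\sigma)(n))=H^c_d(G_n,G_{n-1}).$$

\begin{theorem}
\label{thm:stability}
We have $R/\sigma\geq-2$ and $C/\sigma\geq-1$.
In particular,
$$H_d(\GL_n(F),\GL_{n-1}(F);\Z/2)=0\qquad\text{for }d<2n-2.$$
\end{theorem}

\begin{proof}
We prove both bounds by induction on the rank $n$, the case $n=0$ being clear.
By Lemma \ref{lem:connectivity}\,(3), the complex $(C/\sigma)(n)$ has a finite filtration with quotients
$$(R/\sigma)(n-m)\otimes(k\otimes_RC)(m),\qquad 1\leq m\leq n.$$
By the induction hypothesis and Proposition \ref{prop:cells}, their homology vanishes in degrees below
$$\big(2(n-m)-2\big)+(2m+1)=2n-1.$$
This is the bound for $C/\sigma$ in rank $n$.
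Now consider the exact sequence
$$H_{d+1}((C/\sigma)(n))\longrightarrow H_d(G_n,G_{n-1})\longrightarrow H^c_d(G_n,G_{n-1}).$$
For $d<2n-2$, we have just seen that the left term is zero.
The right term is zero by Proposition \ref{prop:continuous}.
\end{proof}

\begin{remark}
By the universal coefficient theorem, the integral homology group $H_d(G_n,G_{n-1};\Z)$ is $2$-divisible for $d\leq 2n-3$, and uniquely $2$-divisible for $d\leq 2n-4$.
\end{remark}

The range in Theorem \ref{thm:stability} cannot be improved.

\begin{proposition}
\label{prop:sharp}
For $n\geq2$, the map $H_{2n-2}(G_{n-1})\to H_{2n-2}(G_n)$ is not surjective.
\end{proposition}

\begin{proof}
We use the equivariant \'etale Chern classes of \cite{Soule}, and we identify all twists of $\mu_2$ with $k$.
The top Chern class of the standard representation of $G_n$ has components
$$H_{2n-i}(G_n)\longrightarrow H^i_{\text{\'et}}(F,k).$$
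They vanish on the image of the homology of $G_{n-1}$, because the restricted representation has a trivial summand.

For $n=1$, the component $H_1(F^*)\to H^1_{\text{\'et}}(F,k)$ is the Kummer map $a\mapsto(a)$.
The component $H_2(F^*)\to k$ takes the value $1$ on the generator $\beta$ of $H_2(\{\pm1\})$.
On the diagonal torus of $G_n$, the top Chern class is the product of the first Chern classes of the $n$ coordinates.
Its value on the class
$$[u]\times[\pi]\times\beta\times\cdots\times\beta\in H_{2n-2}((F^*)^n)$$
is therefore $(u)\cup(\pi)\in H^2_{\text{\'et}}(F,k)$.
If $u\in\OO^*$ is not a square, this is the class of the quaternion division algebra over $F$, which is non-zero.
\end{proof}

\section{The comparison map}
\label{sec:comparison}

The remaining ingredient is the comparison in infinite rank.
It is a consequence of Suslin's rigidity theorem \cite{SuslinLocal}, which says that $K_*(\OO;\Z/2)\to K_*(\kappa;\Z/2)$ is an isomorphism.
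We include the deduction.

\begin{lemma}
\label{lem:stable}
For all $d$, the map $\varinjlim_nH_d(G_n)\to\varinjlim_nH^c_d(G_n)$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\mathcal{P}_j$ be the groupoid of $F$-vector spaces equipped with a lattice chain (\ref{eqn:chain}).
It is symmetric monoidal under direct sum, and its monoid of components is $\pi_0=\mathbb{N}^{j+1}$.
Applying $C_*$ and $M_*$ in each rank gives a map $R_\bullet\to R^c_\bullet$ of simplicial $E_\infty$-algebras.
Since the buildings $X_n$ are contractible, its realisation is $R\to R^c$.
Every component of $\mathcal{P}_j$ maps to a power of $\sigma$, and localisation of $E_\infty$-algebras commutes with colimits.
It therefore suffices to show that
$$R_j[\pi_0^{-1}]\longrightarrow R^c_j[\pi_0^{-1}]$$
is an equivalence for each $j$.

Let $\Lambda\subset M_{j+1}(\OO)$ be the hereditary order of matrices that are upper triangular modulo $\pi$.
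Then $\mathcal{P}_j$ is the groupoid of finitely generated projective $\Lambda$-modules, and the quotient of $\Lambda$ by its radical is $\kappa^{j+1}$.
By the group completion theorem and the description of parahoric subgroups in Section \ref{sec:continuous}, the displayed map is the map on chains induced by
$$\Omega^\infty K(\Lambda)\longrightarrow\Omega^\infty K(\kappa^{j+1}).$$
This map is bijective on $\pi_0$. We show that it is an isomorphism on $K$-groups with coefficients $\Z/2$, which implies that it is an isomorphism on mod $2$ homology.

It is surjective on these groups, by rigidity for the diagonal subring $\OO^{j+1}\subset\Lambda$.
Let $e\in\Lambda$ be the first diagonal idempotent.
Then $e\Lambda e=\OO$, and $\Lambda/\Lambda e\Lambda$ is a finite ring with $j$ simple modules, each with endomorphism ring $\kappa$.
Since $\Lambda$ is regular, Quillen's localisation and d\'evissage theorems \cite{QuillenK} give a fibre sequence
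$$K(\kappa)^j\longrightarrow K(\Lambda)\longrightarrow K(\OO).$$
By rigidity again, $K_i(\Lambda;\Z/2)$ has order at most that of the finite group $K_i(\kappa;\Z/2)^{j+1}$.
So the surjection is bijective.
\end{proof}

\begin{theorem}
\label{thm:comparison}
The map $H^d_{\cont}(\GL_n(F);\Z/2)\to H^d(\GL_n(F);\Z/2)$ is bijective for $d\leq 2n-2$ and injective for $d=2n-1$.
\end{theorem}

\begin{proof}
Let $d\leq 2n-1$ and $m\geq n$.
By Theorem \ref{thm:stability}, the group $H_{d+1}((C/\sigma)(m+1))$ vanishes, because $d+1<2(m+1)-1$.
Hence the map
$$\sigma:H_d(C(m))\longrightarrow H_d(C(m+1))$$
is injective.
The colimit of these maps is zero, by Lemma \ref{lem:stable}.
Therefore $H_d(C(n))=0$ for $d\leq 2n-1$.
This means that $H_d(G_n)\to H^c_d(G_n)$ is bijective for $d\leq 2n-2$ and surjective for $d=2n-1$.
The continuous cohomology groups are finite dimensional, so the theorem follows by duality.
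\end{proof}

\end{document}
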